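\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb,latexsym}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\cY}{{\mathcal{Y}}}
\newcommand{\cR}{{\mathcal{R}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

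\title[Gasless combustion fronts]{Stability and pulsations of gasless combustion fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a traveling front of the gasless combustion system $u_t=u_{xx}+vg(u)$, $v_t=-vg(u)$ is spectrally and nonlinearly stable whenever the reaction rate $g$ is nondecreasing and the speed $c$ satisfies $g(1)\le 2c^2$. The spectral statement also covers transverse perturbations. For log-concave rates the front has a positive eigenvalue if $g(1)>(11+8\sqrt2)c^2$. For the Arrhenius rate $g(u)=\e^{-\beta/u}$ this gives stability for $0<\beta\le3/2$ and instability for $\beta>11+8\sqrt2$. The known theorems on orbital stability and stable foliations assume spectral stability, which had been checked numerically. In the first range they now hold unconditionally. We further prove that the Arrhenius front loses stability in a Hopf bifurcation which produces pulsating fronts in a homogeneous medium.
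\end{abstract}

\maketitle

\section{Introduction}

Combustion fronts in solid fuels are a standard test case for the stability theory of traveling waves. General accounts of this theory are given in \cite{Sa,VVV}, and the partly parabolic systems that arise in combustion are surveyed in \cite{GLS3}. The basic model is the gasless combustion system
\begin{equation}\label{model}
u_t=u_{xx}+vg(u),\qquad v_t=-vg(u),
\end{equation}
for the temperature $u$ and the fuel concentration $v$. A front moves to the right with speed $c>0$ and converts the fresh state $(0,1)$ into the burnt state $(1,0)$. The most important reaction rate is the Arrhenius law
\begin{equation}\label{arr}
g_\beta(u)=\e^{-\beta/u}\quad\text{for }u>0,\qquad g_\beta(u)=0\quad\text{for }u\le0,
\end{equation}
with $\beta>0$. This model is often written as $u_t=u_{xx}+v\e^{-1/u}$, $v_t=-\beta v\e^{-1/u}$. Multiplying $u$, $t$, $x$ by $\beta$, $\beta$, $\sqrt\beta$, respectively, one arrives at \eqref{model} and \eqref{arr} with the same $\beta$.

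Since the computations of Shkadinskii, Khaikin and Merzhanov \cite{SKM} and the asymptotic analysis of Matkowsky and Sivashinsky \cite{MS}, the front is expected to be stable for small $\beta$ and to give way to pulsating fronts as $\beta$ grows. Numerical work supports this picture and places the transition near $\beta=7$, see \cite{BGHL,BM,GHL}. The limit $\beta\to0$ is studied asymptotically in \cite{VV}.

Rigorous work has gone in two directions. In the first, one assumes that the linearization has no nonzero eigenvalue in the closed right half-plane. Ghazaryan, Latushkin, Schecter and de Souza \cite{GLSS} deduced orbital stability from this assumption, see also \cite{GLS2}, and Latushkin, Schnaubelt and Yang \cite{LSY} constructed a stable foliation near the front. As is pointed out in \cite[\S4]{LSY}, the assumption itself rests on numerical evidence. In the second direction, one changes the model so that the dispersion relation becomes explicit. Stability and bifurcation are established for a free boundary model in \cite{FR}, for a discontinuous step rate at large Lewis number in \cite{BLZ}, and for Lewis numbers near one at large activation energy in \cite{GR}. Pulsating fronts forced by a periodic medium are studied for limiting or simplified models in \cite{MKBSG,MW}. The paper \cite{MW} also reports an instability result for a special linearization at large activation energy. For \eqref{model} and \eqref{arr} we know of no earlier proof of stability in an explicit range of $\beta$, and of no proof that the pulsating fronts of \cite{SKM} exist.

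We prove both statements in this paper. The relevant quantity is the ratio
\begin{equation}\label{kappa}
\kappa=g(1)/c^2
\end{equation}
of the diffusion time of the front to the reaction time in the burnt state. Theorem~\ref{thm:stab} says that the front is stable if $\kappa\le2$, whatever the shape of the nondecreasing rate $g$. Theorem~\ref{thm:unstab} says that it is unstable if $g$ is log-concave and $\kappa>11+8\sqrt2\approx22.3$. For the Arrhenius law one has $\beta\le\kappa<\beta+1$, and Corollary~\ref{cor:arr} gives stability for $\beta\le3/2$ and instability for $\beta>11+8\sqrt2$. Theorem~\ref{thm:hopf} shows that instability first sets in when nonreal eigenvalues cross the imaginary axis at some $\beta_*$, and that pulsating fronts bifurcate there. The two explicit bounds do not meet. We do not compute $\beta_*$, exclude further changes of stability between the bounds, or decide whether the pulsating fronts are stable.

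The system has no comparison principle, its linearization is not selfadjoint, and the profile is not explicit. To prove stability we split the eigenvalue problem into three damped first order equations and estimate them in $L^1$. The weights are Laplace transforms of the remaining lifetime of a fuel particle. Each estimate is an equality for the translation mode. For any other eigenvalue in the closed right half-plane, the estimates together contradict the strict convexity of the Laplace transform. In the bifurcation problem we cannot verify simplicity, transversality or nonresonance of the critical eigenvalues. We use instead analyticity in $\beta$ and a topological argument going back to \cite{AY,CMY,Ize}.

Section~\ref{sec:setting} contains our assumptions and the properties of the profile. The Evans function is constructed in Section~\ref{sec:evans}, and the two criteria are proved in Section~\ref{sec:crit}. Section~\ref{sec:hopf} treats the pulsating fronts and ends with an example.

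{\bf Notation.}\, The space $\cE_0$ with norm $|\cdot|_0$ is either $H^1(\RR)^2$ or $BUC(\RR)^2$. We set $\cE_\alpha=\{Y:\e^{\alpha x}Y\in\cE_0\}$, $|Y|_\alpha=|\e^{\alpha x}Y|_0$ and $|Y|_*=\max\{|Y|_0,|Y|_\alpha\}$. Functions of $x$ are also regarded as functions of $\tau=-x$. A prime denotes the derivative in $x$ and a dot the derivative in $\tau$. Integrals without limits are taken over $\RR$, and $C$ stands for positive constants.

\section{The setting}\label{sec:setting}

The following assumption is in force throughout the paper.

\begin{hypothesis}\label{hyp}
The function $g\in C^3(\RR)$ is nondecreasing, vanishes on $(-\infty,0]$, and satisfies $g(1)>0$. The system \eqref{model} has a traveling wave of speed $c>0$ whose profile converges exponentially to $(1,0)$ at $-\infty$ and to $(0,1)$ at $+\infty$. We call this wave a front.
\end{hypothesis}

For $g=g_\beta$ and each $\beta>0$ there is exactly one such speed, and the front is unique up to translation, see \cite{GLSS,VV} and \cite[\S3.2]{GLS3}.

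We take $c(x-ct)$ and $c^2t$ as new variables, call them $x$ and $t$ again, and put $f=g/c^2$. Then $f(1)=\kappa$, and \eqref{model} becomes
\begin{equation}\label{moving}
u_t=u_{xx}+u_x+vf(u),\qquad v_t=v_x-vf(u).
\end{equation}
The front is a stationary solution $Y_0=(U,V)$ of \eqref{moving}. We set
\[
k=f(U),\qquad \rho=Vf'(U),\qquad P=\dot U=-U'.
\]
For $r>0$ we introduce
\begin{equation}\label{hr}
h_r(\tau)=\int_\tau^\infty \e^{-r(\sigma-\tau)}\,k(\sigma)\exp\Big(-\int_\tau^\sigma k\Big)\dd\sigma,\qquad h=h_1 .
\end{equation}
Thus $r\mapsto h_r(\tau)$ is the Laplace transform of the remaining lifetime of a fuel particle located at $\tau$. The function $h_r$ is positive and solves
\begin{equation}\label{hode}
\dot h_r=(r+k)h_r-k .
\end{equation}

\begin{lemma}\label{lem:profile}
We have $0<U<1$, $0<V\le1$, $P>0$, and
\begin{equation}\label{profile}
\dot V=-kV,\qquad P=U+V-1=hV,\qquad \dot P=P-kV,\qquad \dot k=\rho h\ge0 .
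\end{equation}
As $\tau\to-\infty$, the functions $\e^{-\tau}U$ and $\e^{-\tau}P$ have a common positive limit, and $k$, $\rho$, $1-V$ are $O(\e^{2\tau})$. As $\tau\to\infty$, the functions $V$, $P$, $1-U$, $\kappa-k$, $\rho$ are $O(\e^{-\kappa\tau})$. Moreover,
\begin{gather}
h_r\le\frac{\kappa}{r+\kappa},\qquad h\le U,\label{hbound}\\
\int_0^1\max\Big\{\frac\kappa u,\,1+\kappa\Big\}\,g(u)\dd u\le g(1).\label{speed}
\end{gather}
\end{lemma}

\begin{proof}
The second equation in \eqref{moving} gives $V=\exp(-\int_{-\infty}^\tau k)\in(0,1]$. Adding the two equations, we see that $U'+U+V$ is constant, and the end states force this constant to be $1$. Hence $P=U+V-1$ is bounded and $\dot P=P-kV$. It follows that
\begin{equation}\label{Pint}
P(\tau)=\int_\tau^\infty\e^{\tau-\sigma}kV\dd\sigma=h(\tau)V(\tau)>0 .
\end{equation}
So $U$ increases from $0$ to $1$, $0\le k\le\kappa$, and \eqref{profile} holds.

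Since $f\in C^3$ vanishes on $(-\infty,0]$, we have $k+\rho\le CU^2$. If $U=O(\e^{r\tau})$ as $\tau\to-\infty$ with $0<r<1/2$, then \eqref{Pint} shows that $P$ and $U$ are $O(\e^{2r\tau})$. Starting from a small irrational $r$, we find after finitely many steps that $\e^{-\tau}kV$ is integrable. This gives the asymptotics at $-\infty$. Those at $+\infty$ follow from the formula for $V$, the integrability of $\kappa-k$ near $+\infty$, and $P\le V$.

The first bound in \eqref{hbound} follows by inserting $k\le\frac{\kappa}{r+\kappa}(r+k)$ in \eqref{hr}. The second one is the inequality $U+V-1\le UV$. Finally, $1=\int kV\dd\tau=\int (k/h)\dot U\dd\tau$, so that \eqref{hbound} implies \eqref{speed}.
\end{proof}

The linearization of \eqref{moving} at $Y_0$ is the case $\xi=0$ of
\begin{equation}\label{Lxi}
L_\xi\begin{pmatrix}u\\v\end{pmatrix}
=\begin{pmatrix}u''+u'-\xi^2u+\rho u+kv\\ v'-\rho u-kv\end{pmatrix}.
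\end{equation}
For $\xi>0$ this expression governs perturbations with transverse wave number $\xi$ of the planar front in higher dimensions. We fix $0<\alpha<\min\{1,\kappa\}$ and let $\cL_\xi$ be the realization of $L_\xi$ in $\cE_\alpha$ on its natural domain. The front is called \emph{spectrally stable} if the only point of the spectrum of $\cL_0$ in $\{\re\lambda\ge0\}$ is an algebraically simple eigenvalue at $0$.

\begin{remark}\label{rem:ess}
The limits of $L_\xi$ as $x\to\pm\infty$ are triangular. Their spectra in $\cE_\alpha$ lie on the curves $\{\mu^2+\mu-\xi^2\}$, $\{\mu\}$ and $\{\mu-\kappa\}$ with $\mu\in-\alpha+i\RR$, and hence in the half-plane $\{\re\lambda\le-\alpha(1-\alpha)\}$. To the right of it, the spectrum of $\cL_\xi$ consists of isolated eigenvalues of finite multiplicity, cf.\ \cite{Sa} and \cite[Lemma~3.5]{GLS2}.

Further, the reaction term in \eqref{moving} vanishes for $v=0$. At the burnt state, the diagonal entries $\partial_x^2+\partial_x$ and $\partial_x-\kappa$ generate a bounded and an exponentially stable semigroup in the unweighted space, respectively. Therefore all hypotheses of \cite{GLS2,LSY} hold, except possibly spectral stability, which is Hypothesis~2.4(b) in \cite{LSY}. \hfill$\Diamond$
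\end{remark}

By this remark, Theorem~3.14 of \cite{GLS2} and Theorem~4.1 of \cite{LSY} take the following form. We write $Y_q=(U_q,V_q)=Y_0(\cdot-q)$.

\begin{theorem}[\cite{GLS2,LSY}]\label{thm:quoted}
Assume that the front is spectrally stable. Then there are $\eta,\nu,C>0$ with the following property. If $|Y(0)-Y_0|_*\le\eta$, then the mild solution $Y=(u,v)$ of \eqref{moving} is global, and there is a unique small $q$ such that
\begin{align*}
|Y(t)-Y_q|_0&\le C\,|Y(0)-Y_q|_*,\\
|Y(t)-Y_q|_\alpha+|v(t)-V_q|_0&\le C\e^{-\nu t}\,|Y(0)-Y_q|_*
\end{align*}
for all $t\ge0$. The sets of initial values with the same $q$ are Lipschitz manifolds which foliate the ball $\{|Y-Y_0|_*\le\eta\}$.
\end{theorem}

\section{The Evans function}\label{sec:evans}

Let $\re\lambda>-1/4$ and $\xi\ge0$. We denote by $s=a+ib$ the root of $s^2+s=\lambda+\xi^2$ with $a>-1/2$, and we put
\begin{equation}\label{param}
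\Gamma=1+2s,\qquad n=1+s+\lambda,\qquad m=n-\Gamma=\lambda-s=s^2-\xi^2 .
\end{equation}
Both $\Gamma$ and $n$ have positive real part.

\begin{lemma}\label{lem:param}
If $\re\lambda\ge0$ and $(\lambda,\xi)\ne(0,0)$, then
\[
a>0,\qquad \re n\ge1+a,\qquad |m|\le a(1+2a).
\]
\end{lemma}

\begin{proof}
We have $a+a^2-b^2=\re\lambda+\xi^2\ge0$. Hence $a\ge0$ and $b^2\le a+a^2$, and $a=0$ would imply $\lambda+\xi^2=0$. The bound on $\re n$ is clear. By \eqref{param}, $\im m=2ab$ and $-a\le\re m\le a^2-b^2$. Consequently
\[
|m|^2\le\max\big\{a^2(1+4b^2),\,(a^2+b^2)^2\big\}\le a^2(1+2a)^2.\qedhere
\]
\end{proof}

In the equation $L_\xi(u,v)^T=\lambda(u,v)^T$ we substitute $u=\e^{(1+s)\tau}p$, $v=-\e^{(1+s)\tau}y$ and $z=-\dot p$. The result is the system
\begin{equation}\label{sys}
\dot p=-z,\qquad \dot z=-\Gamma z-ky+\rho p,\qquad \dot y=-(n+k)y+\rho p .
\end{equation}
In terms of the difference $B=z-y$ we also have
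\begin{equation}\label{sysB}
\dot z=-(\Gamma+k)z+kB+\rho p,\qquad \dot B=-\Gamma B+my .
\end{equation}

\begin{lemma}\label{lem:evans}
The system \eqref{sys} has a unique solution tending to $(1,0,0)$ as $\tau\to-\infty$. It is bounded and depends holomorphically on $\lambda$ in the supremum norm. The components $z$ and $y$ are integrable and vanish at $\pm\infty$, and the limit $E_\xi(\lambda)=p(+\infty)$ exists. We have
\begin{equation}\label{large}
\sup|p-1|\le\exp\big(4\|\rho\|_{L^1}/|\Gamma|\big)-1,\qquad \sup|B|\le3\|\rho\|_{L^1}\sup|p| .
\end{equation}
A number $\lambda$ with $\re\lambda\ge0$ is an eigenvalue of $\cL_\xi$ if and only if $E_\xi(\lambda)=0$. In this case the eigenspace is one-dimensional. The eigenfunction is $O(\e^{-x})$ as $x\to\infty$, and it is $O(\e^{rx})$ as $x\to-\infty$ for each $r<\min\{a,\kappa\}$.
\end{lemma}

\begin{proof}
For $\tau\ge\sigma$, let $(z_\sigma,y_\sigma)$ solve the last two equations in \eqref{sys} without the terms $\rho p$, with $z_\sigma(\sigma)=y_\sigma(\sigma)=1$. These functions decay exponentially in $\tau-\sigma$, uniformly in $\sigma$ and locally uniformly in $\lambda$. From $|y_\sigma(\tau)|\le\exp(-\int_\sigma^\tau k)$ we get $\int_\sigma^\infty k|y_\sigma|\le1$, and then $|z_\sigma|\le2$. Thus the kernel
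\[
K(\tau,\sigma)=\int_\sigma^\tau z_\sigma=\frac1\Gamma\Big(1-z_\sigma(\tau)-\int_\sigma^\tau ky_\sigma\Big)
\]
is bounded by $4/|\Gamma|$. The required solution is characterized by
\begin{equation}\label{volterra}
p(\tau)=1-\int_{-\infty}^\tau K(\tau,\sigma)(\rho p)(\sigma)\dd\sigma,\qquad
(z,y)(\tau)=\int_{-\infty}^\tau(z_\sigma,y_\sigma)(\tau)\,(\rho p)(\sigma)\dd\sigma .
\end{equation}
Since $\rho\in L^1$, Volterra iteration gives all assertions up to \eqref{large}.

Let $\re\lambda\ge0$. The coefficient matrix of \eqref{sys} converges exponentially at both ends. The limit has the eigenvalues $0,-\Gamma,-n$ at $\tau=-\infty$ and $0,-\Gamma,-n-\kappa$ at $\tau=+\infty$. The nonzero ones have real part at most $-1-a$. An eigenfunction in $\cE_\alpha$ yields a solution of \eqref{sys} which is $O(\e^{-(1+a-\alpha)\tau})$ on $\RR$. We now use the standard asymptotic theory of such systems \cite{Co}. The solutions obeying this bound at $-\infty$ form a one-dimensional space, which is spanned by the solution constructed above. The solutions obeying it at $+\infty$ are exactly those tending to $0$. They decay at every rate less than
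\[
\min\{\re\Gamma,\ \re n+\kappa\}\ge1+a+\min\{a,\kappa\}.
\]
So an eigenvalue is a zero of $E_\xi$. Conversely, at a zero of $E_\xi$ the function $(u,v)$ has the stated decay. The equation gives the same bounds for its derivatives, and hence it is an eigenfunction.
\end{proof}

We abbreviate $E=E_0$. For the Arrhenius law the next lemma is known from \cite{GLSS}. We include a short proof which applies to every $g$.

\begin{lemma}\label{lem:zero}
We have $E(0)=0$ and $E'(0)>0$, and $0$ is an algebraically simple eigenvalue of $\cL_0$. The function $(kV,-kV)$ does not belong to the range of $\cL_0$.
\end{lemma}

\begin{proof}
The derivative $Y_0'$ is an eigenfunction for $\lambda=0$. Hence $E(0)=0$, and at $\lambda=0$ we have $p=C\e^{-\tau}P$ and $z=C\e^{-\tau}kV$ with $C>0$. For general $\lambda$, equations \eqref{hode}, \eqref{profile} and \eqref{sysB} give $(kp-hz)\dot{\ }=h(2sz-kB)$, so that
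\[
\kappa E(\lambda)=\int h(2sz-kB)\dd\tau .
\]
Here $s=\lambda+O(\lambda^2)$, $\|B\|_{L^1}=O(|m|)=O(|s|^2)$, and $z\in L^1$ is continuous in $\lambda$. Therefore $\kappa E'(0)=2C\int h\e^{-\tau}kV\dd\tau>0$.

Next, we set
\[
u^*(x)=\int_{-\infty}^x\e^{x'}k\dd x',\qquad v^*(x)=\int_{-\infty}^x\e^{x'}kh\dd x' .
\]
Equation \eqref{hode} implies $u^*-v^*=\e^xh$. Since $k'=-\rho h$, these functions solve the adjoint equations
\[
(u^*)''-(u^*)'+\rho(u^*-v^*)=0,\qquad -(v^*)'+k(u^*-v^*)=0 .
\]
They and their derivatives are $O(\min\{1,\e^x\})$. Thus $\pi(u,v)=\int(u^*u+v^*v)\dd x$ is a bounded functional on $\cE_\alpha$ which vanishes on the range of $\cL_0$. Integrating by parts and using $h\le U$, we obtain
\[
\pi(Y_0')=-\int\e^xk\,\big(U-h(1-V)\big)\dd x<0,\qquad \pi(kV,-kV)=\int\e^xhkV\dd x>0 .
\]
Hence neither function is in the range. As the kernel is one-dimensional, the lemma follows.
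\end{proof}

\section{Stable and unstable fronts}\label{sec:crit}

We can now prove the stability criterion.

\begin{theorem}\label{thm:stab}
Assume Hypothesis~\ref{hyp} and $g(1)\le2c^2$. Then the following assertions hold.
\begin{itemize}
\item[(i)] The front is spectrally stable.
\item[(ii)] For $\xi>0$ the operator $\cL_\xi$ has no eigenvalue with $\re\lambda\ge0$.
\item[(iii)] The front is nonlinearly stable with asymptotic phase, and a neighborhood of it is foliated by stable manifolds, in the sense of Theorem~\ref{thm:quoted}.
\end{itemize}
\end{theorem}

\begin{proof}
In view of Remark~\ref{rem:ess}, Theorem~\ref{thm:quoted} and Lemmas~\ref{lem:evans} and~\ref{lem:zero}, it suffices to show that $E_\xi(\lambda)\ne0$ if $\re\lambda\ge0$ and $(\lambda,\xi)\ne(0,0)$. Suppose that $E_\xi(\lambda)=0$. Let $(p,z,y)$ be the solution from Lemma~\ref{lem:evans}, and put
\[
\gamma=\re\Gamma=1+2a,\qquad F=\rho|p| .
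\]
The functions $|z|$, $|B|$, $|y|$ are locally Lipschitz and integrable, and they vanish at $\pm\infty$. The differential inequalities below hold almost everywhere and can thus be integrated over $\RR$.

1) Since $p(+\infty)=0$, we have $|p(\tau)|\le\int_\tau^\infty|z|$. Using $\rho h=\dot k\ge0$, $k(-\infty)=0$ and Fubini's theorem, we infer
\begin{equation}\label{e1}
\int hF=\int\dot k\,|p|\le\int k|z| .
\end{equation}

2) The first equation in \eqref{sysB} and \eqref{hode} yield
\[
\big(h_\gamma|z|\big)\dot{\ }\le\big(\dot h_\gamma-(\gamma+k)h_\gamma\big)|z|+h_\gamma\big(k|B|+F\big)
=-k|z|+h_\gamma\big(k|B|+F\big),
\]
and hence
\begin{equation}\label{e2}
\int k|z|\le\int h_\gamma F+\int kh_\gamma|B| .
\end{equation}

3) In the same way, the second equation in \eqref{sysB} gives
\[
\big(h_\gamma|B|\big)\dot{\ }\le-k(1-h_\gamma)|B|+|m|\,h_\gamma|y| .
\]
By \eqref{hbound} we have $1-h_\gamma\ge\gamma h_\gamma/\kappa$, and $|m|\le a\gamma$ by Lemma~\ref{lem:param}. Therefore
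\begin{equation}\label{e3}
\int kh_\gamma|B|\le\kappa a\int h_\gamma|y| .
\end{equation}

4) The function $H=h_{1+a}-h_\gamma$ is nonnegative and satisfies $\dot H=(1+a+k)H-ah_\gamma$. Since $\re n\ge1+a$, the last equation in \eqref{sys} implies $(H|y|)\dot{\ }\le-ah_\gamma|y|+HF$. So
\begin{equation}\label{e4}
a\int h_\gamma|y|\le\int HF .
\end{equation}

Combining \eqref{e1}--\eqref{e4} and using $\kappa\le2$, we arrive at $\int hF\le\int(h_\gamma+2H)F$; that is,
\[
\int\big(h_1-2h_{1+a}+h_{1+2a}\big)F\dd\tau\le0 .
\]
On the other hand, $a>0$, and \eqref{hr} shows that
\[
\big(h_1-2h_{1+a}+h_{1+2a}\big)(\tau)
=\int_\tau^\infty\big(1-\e^{-a(\sigma-\tau)}\big)^2\,k(\sigma)\exp\Big(-\int_\tau^\sigma(1+k)\Big)\dd\sigma>0
\]
for every $\tau$. Thus $F=0$. Now \eqref{volterra} gives $p\equiv1$, which contradicts $E_\xi(\lambda)=0$.
\end{proof}

For real $\lambda>0$ and $\xi=0$ the coefficient $m$ is positive. We exploit this sign to obtain a result in the opposite direction.

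\begin{theorem}\label{thm:unstab}
Assume Hypothesis~\ref{hyp} and
\begin{equation}\label{unstab}
(1+\kappa)\int_0^1g(u)^2\dd u>(6+4\sqrt2)\,g(1)\int_0^1g(u)\dd u .
\end{equation}
Then $\cL_0$ has a positive eigenvalue. If $\log g$ is concave on $\{u\le1:g(u)>0\}$, then \eqref{unstab} holds whenever $\kappa>11+8\sqrt2$.
\end{theorem}

\begin{proof}
Suppose that $E(\lambda)\ne0$ for all $\lambda>0$. Let $\xi=0$ and $s>0$, so that $\lambda=s(1+s)$, $n=(1+s)^2$ and $m=s^2$. The function $A=p-B/\Gamma$ is real, has the limits $1$ at $-\infty$ and $E(\lambda)$ at $+\infty$, and
\begin{equation}\label{sysA}
\dot A=-\frac n\Gamma\,y,\qquad \dot y=-(n+k)y+\rho A+\frac\rho\Gamma B,\qquad \dot B=-\Gamma B+my .
\end{equation}
If $A\ge0$ on $\RR$, then Volterra iteration of the last two equations from $-\infty$ shows that $y\ge0$ and $B\ge0$. In this case $A$ is nonincreasing and $\inf A=E(\lambda)\ne0$. So the continuous function $s\mapsto\inf A$ has no zero on $(0,\infty)$. It is positive for large $s$ by \eqref{large}. Hence $A>0$ and $B\ge0$ for every $s>0$.

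We take $s=\sqrt2-1$, so that $n=2$ and $\Gamma=2\sqrt2-1$, and set $W=\e^{2\tau}/V$. Then \eqref{sysA} yields
\[
(W\dot A)\dot{\ }+\frac2\Gamma\,W\rho A\le0 .
\]
As in Jacobi's classical argument, we multiply by $\varphi^2/A$ for $\varphi\in C^1_c(\RR)$ and integrate by parts. This gives
\begin{equation}\label{jacobi}
\frac2\Gamma\int W\rho\varphi^2\le\int W\Big(2\varphi\dot\varphi\,\frac{\dot A}{A}-\varphi^2\frac{\dot A^2}{A^2}\Big)\le\int W\dot\varphi^2 .
\end{equation}
For $\varphi=\e^{-\tau}P$, the functions $W\varphi^2=hP$, $W\dot\varphi^2=k^2V$ and $W\rho\varphi^2=\dot kP$ are integrable. By a cutoff, the inequality between the outer terms of \eqref{jacobi} holds for this $\varphi$. Since $\int\dot kP=\int k^2V-\int kP$ and $2/(2-\Gamma)=6+4\sqrt2$, it says that
\[
\int k^2V\dd\tau\le(6+4\sqrt2)\int kP\dd\tau .
\]
We insert $V\ge(1+1/\kappa)P$ from \eqref{hbound}, $P\dd\tau=\mathrm{d}U$ and $k=\kappa g(U)/g(1)$. The result contradicts \eqref{unstab}.

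If $g$ is log-concave, then $g'(u)g(\tilde u)\le g(u)g'(\tilde u)$ for $\tilde u\le u\le1$. Integrating in $\tilde u$, we get $g'G\le g^2$ for $G(u)=\int_0^ug$. Hence
\[
g(1)G(1)=\int_0^1(g'G+g^2)\le2\int_0^1g^2,
\]
and \eqref{unstab} follows from $1+\kappa>12+8\sqrt2$.
\end{proof}

\begin{corollary}\label{cor:arr}
For the Arrhenius rate \eqref{arr} we have $\beta\le\kappa<\beta+1$. If $0<\beta\le3/2$, then all assertions of Theorem~\ref{thm:stab} hold. If $\beta>11+8\sqrt2$, then $\cL_0$ has a positive eigenvalue.
\end{corollary}

\begin{proof}
Set $\psi(u)=g_\beta(u)/g_\beta(1)=\e^{\beta-\beta/u}$. The substitution $u=1/(1+r)$ gives
\[
\int_0^1\psi\dd u=\int_0^\infty\frac{\e^{-\beta r}}{(1+r)^2}\dd r>\frac1{\beta+2},
\]
and so $\kappa<\beta+1$ by \eqref{speed}.

Suppose that $\beta\le3/2$ and $\kappa\ge2$. Then \eqref{speed} implies
\[
1\ge3\int_{2/3}^1\e^{\frac32(1-\frac1u)}\dd u+2\int_{1/2}^\infty\frac{\e^{-3r/2}}{1+r}\dd r .
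\]
We apply Jensen's inequality to the first integral and use $1+r\le\frac32\e^{\frac23(r-\frac12)}$ in the second. It follows that
\[
1\ge\exp\Big(\frac32-\frac92\log\frac32\Big)+\frac8{13}\,\e^{-3/4}>0.72+0.29,
\]
which is false. Hence $\kappa<2$ for $\beta\le3/2$, and Theorem~\ref{thm:stab} applies.

Finally, suppose that $\kappa<\beta$. The function $\Psi=U\psi(U)-(1-V)$ vanishes at $\pm\infty$, and
\[
\dot\Psi=\psi(U)V\Big((U+\beta)\frac hU-\kappa\Big).
\]
Since $h/U\to1$ as $\tau\to-\infty$, both $\dot\Psi$ and $\Psi$ are positive near $-\infty$. Wherever $\Psi\ge0$, we have $V\ge1-U\psi$, and thus
\[
(U+\beta)\frac hU=\frac{U+\beta}U\Big(1-\frac{1-U}V\Big)\ge(U+\beta)\frac{1-\psi}{1-U\psi}\ge\beta .
\]
The last step is equivalent to $\e^{\beta r}-1\ge\beta r$ for $r=1/U-1$. So $\Psi$ is strictly increasing on $\RR$, which is impossible. Therefore $\kappa\ge\beta$. As $g_\beta$ is log-concave, Theorem~\ref{thm:unstab} gives the last assertion.
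\end{proof}

\section{Pulsating fronts}\label{sec:hopf}

We now take $g=g_\beta$ and write $c(\beta)$, $\kappa(\beta)$ and $E(\lambda,\beta)$ to indicate the dependence on $\beta$. A \emph{pulsating front} with mean speed $c>0$ and frequency $\omega>0$ is a classical solution of \eqref{model} on $\RR^2$ of the form
\begin{equation}\label{puls}
(u,v)(t,x)=\Theta\big(c(x-ct),\,\omega cx\big).
\end{equation}
Here the profile $\Theta(x,\phi)$ is $2\pi$-periodic and not constant in $\phi$, and it tends to $(1,0)$ as $x\to-\infty$ and to $(0,1)$ as $x\to\infty$, uniformly in $\phi$. In the frame moving with speed $c$, such a solution is time periodic and not stationary.

\begin{theorem}\label{thm:hopf}
There are $\beta_*\in(3/2,\,11+8\sqrt2\,]$ and $\omega_*>0$ such that the following assertions hold.
\begin{itemize}
\item[(i)] For $\beta\le\beta_*$ the operator $\cL_0$ has no eigenvalue with positive real part. For all but at most finitely many $\beta\in(0,\beta_*)$ the front is spectrally stable, so that Theorem~\ref{thm:quoted} applies.
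\item[(ii)] For all $\beta>\beta_*$ close to $\beta_*$ there is an eigenvalue with positive real part, and it tends to $i\omega_*$ as $\beta\to\beta_*$.
\item[(iii)] There is a sequence $\beta_j\to\beta_*$ for which \eqref{model} with $g=g_{\beta_j}$ has a pulsating front. The mean speeds and frequencies of these solutions tend to $c(\beta_*)$ and $\omega_*$. For some $\epsilon>0$ their profiles satisfy
\[
\sup_{x,\phi}\e^{\epsilon|x|}\,|\Theta_j(x,\phi)-Y_0(x)|\longrightarrow0,
\]
where $Y_0$ is the front at $\beta=\beta_*$.
\end{itemize}
\end{theorem}

We first write the problem as a fixed point equation and prove three lemmas. In the variables of \eqref{moving}, the function \eqref{puls} reads $\Theta(x,\omega(x+t))$. The components $u,v$ of $\Theta$ thus have to solve
\begin{equation}\label{pulseq}
v_x=f(u)v,\qquad -u_x-(\partial_x+\omega\partial_\phi)^2u=v_x,\qquad f(u)=\kappa\,\e^{\beta-\beta/u}.
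\end{equation}
The number $\kappa$ is now an unknown which determines $c$ through \eqref{kappa}. These coordinates are customary for fronts in periodic media \cite{X}. Their advantage here is that the fuel equation does not contain $\omega$, so that no derivatives are lost when $\omega$ varies.

Fix $\beta_0,\omega_0>0$. Let $(U^0,V^0)$ be the front for $\beta_0$, and put $\kappa_0=\kappa(\beta_0)$. For imaginary $\lambda$ and $\xi=0$, the number $a=a(\lambda)=\re s$ satisfies $|\lambda|^2=a(1+a)(1+2a)^2$ and hence increases with $|\lambda|$. We choose
\[
0<\epsilon<\min\{1,\ \kappa_0/2,\ a(i\omega_0)\},\qquad \vartheta(x)=\min\{\e^{\epsilon x},\e^{-x}\}.
\]
For $j\in\{0,1,2\}$ let $\cC_j$ be the space of continuous complex functions with finite norm $\|w\|_j=\sup|w|/\vartheta^j$. Let $\cX_j$ be the space of series $w=\sum_{l\in\mathbb{Z}}w_l(x)\e^{il\phi}$ with finite norm $\sum_l\|w_l\|_j$. Then $\cX_0$ is a Banach algebra and $\cX_j=\vartheta^j\cX_0$. We also need the space $\cY=\{\tilde v\in\cX_2:\tilde v_x\in\cX_2\}$.

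For small $w\in\cX_1$ we set
\begin{equation}\label{vdef}
u=U^0+w,\qquad v(x,\phi)=\exp\Big(-\int_x^\infty f\big(u(x',\phi)\big)\dd x'\Big).
\end{equation}
This solves the first equation in \eqref{pulseq}. To treat the second one, we use the fundamental solution
\[
G_\lambda(x)=\frac1\Gamma\begin{cases}\e^{-(1+s+\lambda)x},&x\ge0,\\ \e^{(s-\lambda)x},&x\le0,\end{cases}
\]
of $-\partial_x-(\partial_x+\lambda)^2$. We define $(\cR_\omega\tilde v)_l=G_{il\omega}*\tilde v_l'$ for $\tilde v\in\cY$, and
\[
\cF(w,\kappa;\omega,\beta)=\big(w-\cR_\omega(v-V^0),\ w_0(0)\big).
\]
The second component of $\cF$ removes the translations in $x$.

\begin{lemma}\label{lem:map}
The map $(w,\kappa,\beta)\mapsto v-V^0$ is holomorphic from a neighborhood of $(0,\kappa_0,\beta_0)$ in $\cX_1\times\CC^2$ to $\cY$. The operator $\cR_\omega:\cY\to\cX_1$ is compact and norm continuous in $\omega$ near $\omega_0$. Each real zero of $\cF$ near $(0,\kappa_0;\omega_0,\beta_0)$ yields a classical solution \eqref{puls} of \eqref{model}.
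\end{lemma}

\begin{proof}
1) Lemma~\ref{lem:profile} shows that $\vartheta\le CU^0$, so that $w/U^0$ is small in $\cX_0$. On the complex disc $|u-U^0(x)|\le U^0(x)/2$ we have $\re(\beta/u)\ge1/(CU^0(x))$, and hence $|f(u)|\le CU^0(x)^2$. These bounds are uniform in $x$ and in complex $(\kappa,\beta)$ near $(\kappa_0,\beta_0)$. Cauchy's estimates give
\[
f(U^0+w)-f(U^0)=\sum_{j\ge1}f_j(x)\,(w/U^0)^j,\qquad |f_j|\le C2^j(U^0)^2 .
\]
This difference is therefore bounded in $\vartheta U^0\cX_0$, and its integral $J$ over $(x,\infty)$ is bounded in $\min\{1,\e^{-2x}\}\cX_0$. We have
\[
v=\exp\Big(-\int_x^\infty f(U^0)\Big)\,\e^{-J}.
\]
The first factor is $1+O(\e^{-2x})$ as $x\to\infty$. It is $O(\e^{2\epsilon x})$ as $x\to-\infty$, because $\re\kappa>2\epsilon$. Consequently $v-V^0$ and $v_x=f(u)v$ are bounded in $\cX_2$, and $(V^0)'\in\cX_2$. The values of their Fourier coefficients are holomorphic in $(w,\kappa,\beta)$. Together with boundedness, this proves holomorphy in norm.

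2) We have $\vartheta(x-x')\le\vartheta(x)\max\{\e^{x'},\e^{-\epsilon x'}\}$. For $l\ne0$ and $\lambda=il\omega$, convolution with $G_\lambda$ thus has norm at most
\[
\frac1{|\Gamma|}\Big(\frac1a+\frac1{a-\epsilon}\Big)\le\frac C{|l|}
\]
on $\cC_1$, and it is norm continuous in $\omega$. For $l=0$ an integration by parts gives
\[
(\cR_\omega\tilde v)_0(x)=-\int_{-\infty}^x\e^{x'-x}\,\tilde v_0(x')\dd x' .
\]
For each fixed $l$ and for $\tilde v$ in a bounded subset of $\cY$, the functions $(\cR_\omega\tilde v)_l/\vartheta$ are bounded and equicontinuous, and they converge uniformly as $x\to\pm\infty$. So each mode of $\cR_\omega$ is compact by the Arzel\`a--Ascoli theorem. As the norms of the modes tend to $0$, the second assertion follows.

3) At a real zero of $\cF$ we have $u\ge U^0/2>0$, and \eqref{pulseq} holds in the sense of distributions. In the original variables, $u$ is then a bounded solution of the heat equation with the bounded source $vg(u)$, and $v=\exp(-\int_{-\infty}^tg(u)\dd t')$. Parabolic regularity shows that $u$ is H\"older continuous and $u_x$ is bounded. Since $g'(u)$ decays exponentially as $t\to-\infty$, the function $v$ is locally Lipschitz. Hence the source is locally H\"older continuous and the solution is classical.
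\end{proof}

\begin{lemma}\label{lem:analytic}
On the subspace where $w$ does not depend on $\phi$, the derivative of $\cF$ with respect to $(w,\kappa)$ at $(0,\kappa_0;\omega_0,\beta_0)$ is invertible. The zeros of $\cF$ in this subspace near that point form a holomorphic branch $\beta\mapsto(w^\beta,\kappa(\beta))$, which for real $\beta$ consists of the fronts. The function $E$ is holomorphic near each point of $\{\re\lambda>-1/4\}\times(0,\infty)$.
\end{lemma}

\begin{proof}
The derivative is a compact perturbation of the identity by Lemma~\ref{lem:map}. Let $(w,\tilde\kappa)$ belong to its kernel, and let $\tilde v$ be the corresponding variation of $v$. Then
\[
\tilde v'=k\tilde v+\rho w+\frac{\tilde\kappa}{\kappa_0}kV^0,\qquad -w'-w''=\tilde v' .
\]
This means that $\cL_0(w,\tilde v)=-(\tilde\kappa/\kappa_0)(kV^0,-kV^0)$. By Lemma~\ref{lem:zero}, $\tilde\kappa=0$ and $w$ is a multiple of $(U^0)'$. Since $w(0)=0$, we get $w=0$. So the derivative is invertible.

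On the subspace in question $\cF$ does not depend on $\omega$, and the implicit function theorem gives the branch. For real $\beta$ its points are real and yield fronts. By uniqueness, these are the fronts considered before. The bounds in part 1) of the previous proof show that $k\in L^\infty$ and $\rho\in L^1$ are holomorphic along the branch. For complex $\beta$ close to $\beta_0$ we still have $\inf\re(n+k)>0$. Thus the kernel $K$ stays bounded, and the Volterra series for \eqref{volterra} converges locally uniformly in $(\lambda,\beta)$.
\end{proof}

The next lemma is a finite-dimensional version of the generalized Hopf theorems in \cite{AY,CMY,Ize}. We give a proof for completeness.

\begin{lemma}\label{lem:top}
Let $Q\subset\RR^2$ be a closed rectangle and let $l_1,\dots,l_M$ be positive integers. Let $\Phi$ be a continuous map from a neighborhood of $Q\times\{0\}$ in $Q\times\CC^M$ to $\CC^M$ which commutes with the action $(\zeta_j)\mapsto(\e^{il_j\theta}\zeta_j)$ of the circle. Assume that
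\[
\Phi_j(q,\zeta)=\mu_j(q)\zeta_j+O(|\zeta|^2)
\]
uniformly in $q\in Q$, where the continuous functions $\mu_j$ do not vanish on $\partial Q$ and have winding numbers $d_j$ along $\partial Q$. If $\sum_jd_j/l_j\ne0$, then $\Phi$ has zeros with arbitrarily small $\zeta\ne0$.
\end{lemma}

\begin{proof}
Let $\chi$ run over a small sphere around $0$ in $\CC^M$. Suppose that
\[
S(q,\chi)=\Phi\big(q,\chi_1^{l_1},\dots,\chi_M^{l_M}\big)
\]
has no zero. Since $S_j(q,\e^{i\theta}\chi)=\e^{il_j\theta}S_j(q,\chi)$, the map $S$ is a section of $\bigoplus_j\mathcal O(l_j)$ over $Q\times\CC P^{M-1}$. Over $\partial Q$, the linear homotopy from $S$ to $(\mu_j(q)\chi_j^{l_j})_j$ has no zero. We attach this homotopy to $Q$ as a collar. Over a second disc we take the section $(\chi_j^{l_j})_j$, and we glue the two pieces with the transition functions $\mu_j$.

The result is a nowhere vanishing section of a sum of $M$ line bundles over $S^2\times\CC P^{M-1}$. Their first Chern classes are $l_j\mathsf x+d_j\mathsf y$, where $\mathsf x$ is the hyperplane class and $\mathsf y$ is a generator of $H^2(S^2)$. Because $\mathsf x^M=\mathsf y^2=0$, the Euler class equals
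\[
\prod_j(l_j\mathsf x+d_j\mathsf y)=\Big(\prod_jl_j\Big)\Big(\sum_j\frac{d_j}{l_j}\Big)\,\mathsf x^{M-1}\mathsf y\ne0 .
\]
A bundle with nonzero Euler class has no nowhere vanishing section, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
(i) and (ii). By Lemmas~\ref{lem:zero} and~\ref{lem:analytic}, the function $D(\lambda,\beta)=E(\lambda,\beta)/\lambda$ is holomorphic and does not vanish at $\lambda=0$. For real $\beta$ its zeros are symmetric about the real axis. Those in $\{\re\lambda\ge0\}$ are the nonzero eigenvalues in this half-plane, and by \eqref{large} they are bounded locally uniformly in $\beta$.

Let $\cU$ be the set of $\beta>0$ for which $D$ has a zero with positive real part, and let $\cI$ be the set for which it has an imaginary zero. Then $\cU$ is open, while $\cI$ and $\cU\cup\cI$ are closed in $(0,\infty)$. We define $\beta_*=\inf\cU$. Corollary~\ref{cor:arr} shows that $\cU\cup\cI$ does not meet $(0,3/2]$ and that $3/2<\beta_*\le11+8\sqrt2$. Moreover, $\beta_*\in\cI\setminus\cU$.

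We claim that $\cI$ has no accumulation point in $(0,\beta_*]$. Otherwise let $\beta'$ be the smallest one. For $\beta$ near $\beta'$, let $\lambda_1(\beta),\dots,\lambda_N(\beta)$ be the zeros of $D(\cdot,\beta)$ close to the imaginary zeros of $D(\cdot,\beta')$, listed with multiplicity. The symmetric function
\[
R(\beta)=\prod_{i,j}\big(\lambda_i(\beta)+\lambda_j(\beta)\big)
\]
is holomorphic near $\beta'$. It vanishes on $\cI$, and therefore identically. For real $\beta$ slightly less than $\beta'$ we thus have $\lambda_i+\lambda_j=0$ for some $i,j$. Since $\beta\notin\cU$, both numbers are imaginary. So $\cI$ contains an interval to the left of $\beta'$, contrary to the choice of $\beta'$. This proves the claim, and hence (i).

By the claim, no zero lies on the imaginary axis if $|\beta-\beta_*|$ is small and positive. For $\beta>\beta_*$ close to $\beta_*$, the number of zeros with positive real part near each imaginary zero of $D(\cdot,\beta_*)$ is therefore independent of $\beta$. By the definition of $\beta_*$, one of these numbers is positive. By symmetry we may take the corresponding imaginary zero to be $i\omega_*$ with $\omega_*>0$. This gives (ii).

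(iii). We take $(\omega_0,\beta_0)=(\omega_*,\beta_*)$ in the construction of $\cF$ and restrict $\cF$ to real arguments. It commutes with the shifts in $\phi$. With $Z=(w-w^\beta,\kappa-\kappa(\beta))$, Lemmas~\ref{lem:map} and~\ref{lem:analytic} give
\[
\cF=\mathcal A(\omega,\beta)Z+O(\|Z\|^2).
\]
The operator $\mathcal A$ is a compact perturbation of the identity, is norm continuous in $(\omega,\beta)$, and acts separately on the Fourier modes. It is invertible on the mode $l=0$, to which $\kappa$ belongs. On the mode $l\ne0$ it equals $T(il\omega,\beta)$, where
\[
T(\lambda,\beta)w=w-G_\lambda*\tilde v',\qquad \tilde v=-V\int_x^\infty f'(U)w\dd x',
\]
and $(U,V)$ is the front for $\beta$. As an operator on $\cC_1$, this is holomorphic in $\lambda$ near $il\omega_*$.

Let $\lambda$ be close to $il\omega_*$ with $\re\lambda\ge0$. If $T(\lambda,\beta)w=0$ and $w\ne0$, then
\begin{equation}\label{conj}
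\tilde v'=k\tilde v+\rho w,\qquad -w'-(\partial_x+\lambda)^2w=\tilde v' ,
\end{equation}
and so $\e^{\lambda x}(w,\tilde v)$ is an eigenfunction of $\cL_0$ for $\lambda$. Conversely, write an eigenfunction in this form. Then \eqref{conj} holds, and the decay in Lemma~\ref{lem:evans} shows that $w\in\cC_1$ and $\tilde v(+\infty)=0$. Hence $\tilde v$ is given by the above integral. Since $G_\lambda*\tilde v'$ is the only bounded solution of the second equation in \eqref{conj}, we get $T(\lambda,\beta)w=0$. Thus $T(\lambda,\beta)$ fails to be invertible exactly if $\lambda$ is an eigenvalue, and then its kernel and cokernel are one-dimensional.

Let $1=l_1<\dots<l_M$ be the positive integers $l$ for which $il\omega_*$ is an eigenvalue at $\beta=\beta_*$. The kernel and the cokernel of $\mathcal A(\omega_*,\beta_*)$ can be identified with $\CC^M$, where the shifts in $\phi$ act as in Lemma~\ref{lem:top}. We perform the Lyapunov--Schmidt reduction with projections chosen mode by mode. The small zeros of $\cF$ then correspond to the zeros of a continuous equivariant map $\Phi$ with
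\[
\Phi_j(\omega,\beta,\zeta)=\mu_j(il_j\omega,\beta)\,\zeta_j+O(|\zeta|^2).
\]
Here $\mu_j(\lambda,\beta)$ is the scalar Schur complement of $T(\lambda,\beta)$ near $(il_j\omega_*,\beta_*)$. It is continuous, it is holomorphic in $\lambda$, and its zeros with $\re\lambda\ge0$ are exactly the eigenvalues there. In particular, $\mu_j(\cdot,\beta_*)$ does not vanish identically.

Take $\delta>0$ so small that $il_j\omega_*$ is the only zero of $\mu_j(\cdot,\beta_*)$ in the disc $|\lambda-il_j\omega_*|\le2l_j\delta$, for each $j$. Then take $\delta'\in(0,\delta)$ so small that two conditions hold for $|\beta-\beta_*|\le\delta'$: all zeros in this disc satisfy $|\lambda-il_j\omega_*|<l_j\delta$, and $\beta\in\cI$ only if $\beta=\beta_*$. Let
\[
Q=\{(\omega,\beta):|\omega-\omega_*|\le\delta,\ |\beta-\beta_*|\le\delta'\}.
\]
On $Q$ the function $\mu_j(il_j\omega,\beta)$ is the product of a nowhere vanishing function and of factors $il_j\omega-\lambda(\beta)$, where the zeros $\lambda(\beta)$ are chosen continuous in $\beta$. The imaginary part of each factor has the sign $\pm$ on the side $\omega=\omega_*\pm\delta$. Its real part is positive on the side $\beta=\beta_*-\delta'$ and nonzero on the side $\beta=\beta_*+\delta'$. For a suitable orientation of $\partial Q$, the factor therefore has winding number $1$ if $\re\lambda(\beta_*+\delta')>0$, and $0$ otherwise. Hence the winding numbers $d_j$ of the functions $\mu_j$ are nonnegative, and $d_1\ge1$ by (ii).

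Lemma~\ref{lem:top} now yields zeros of $\cF$ with $(\omega,\beta)\in Q$ and arbitrarily small $Z$ for which some $w_{l_j}$ is nonzero. By Lemma~\ref{lem:map} they are pulsating fronts. Letting $\delta$ and $Z$ tend to $0$, we obtain a sequence with $(\omega,\beta,\kappa)\to(\omega_*,\beta_*,\kappa(\beta_*))$, $w\to0$ in $\cX_1$ and $v-V^0\to0$ in $\cX_2$. This proves (iii).
\end{proof}

We end with an example which shows how Theorem~\ref{thm:stab} can be applied without knowing the speed, and how much room there is for improving its constant.

\begin{example}{\em Ignition kinetics.}
By \eqref{speed}, the condition $\kappa\le2$ holds whenever
\[
\int_0^1g(u)\dd u\ge\tfrac13\,g(1).
\]
So a front satisfying Hypothesis~\ref{hyp} is stable as soon as the mean reaction rate is at least one third of the rate in the burnt state. This applies, for instance, to every smooth nondecreasing $g$ which vanishes below an ignition temperature and is constant on $[2/3,1]$, however it varies in between.

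For comparison, consider the discontinuous rate which jumps from $0$ to $1$ at $u=\theta$. It is not covered by Hypothesis~\ref{hyp}, but its front is explicit and has $\kappa=\theta/(1-\theta)$. In the limit of infinite Lewis number, its stability threshold is $\kappa=6$, see \cite{BLZ}. One therefore cannot expect Theorem~\ref{thm:stab} to hold with a constant larger than $6$ in place of $2$. We do not know the optimal constant.
\end{example}

\end{document}
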